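\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbF}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\EMPTY}{\varnothing}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{appthm}{Theorem}
\renewcommand{\theappthm}{\Alph{appthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[C*-algebras, mixing transformations and factors]{Classifying separable C*-algebras by unitary orbits, mixing transformations and factors}
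\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every orbit equivalence relation of a Polish group, and hence isomorphism of separable C$^*$-algebras, Borel reduces to an action of the unitary group, to conjugacy of mixing measure preserving transformations, and to isomorphism of II$_1$ factors. We also show that every Polish group is a quotient of a closed subgroup of the unitary group.
\end{abstract}

\maketitle

\section{Introduction}

To classify one kind of object by another is to assign complete invariants of the second kind to objects of the first, in a definable way. For equivalence relations $E$ and $F$ on standard Borel spaces this is made precise by \emph{Borel reducibility}: $E\leq_B F$ means that some Borel map $\Theta$ satisfies
\[
xEy\iff\Theta(x)F\Theta(y).
\]
If $F$ can be taken to be the orbit equivalence relation of a Borel action of a Polish group, then $E$ is \emph{below a group action}. Such an $E$ is \emph{complete} if every relation below a group action reduces to it.

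Elliott, Farah, Paulsen, Rosendal, Toms and T\"ornquist \cite[Theorem 1.1]{EFPRTT} placed isomorphism of separable C$^*$-algebras below a group action. They did the same for complete isometry and $n$-isometry of separable operator spaces and systems, and for unital complete isometry and order isomorphism of separable operator systems. Their acting groups are built from the isometry group of the Urysohn space, which contains every Polish group. Sabok \cite{Sab} then proved that isomorphism of separable C$^*$-algebras is complete, and Zielinski \cite{Zie} that the commutative algebras suffice.

The measurable counterparts of these problems lie below actions of a much smaller group, the unitary group $U(\ell_2)$ with the strong topology, and their exact complexity has remained undetermined. Isomorphism of factors is neither Borel nor classifiable by countable structures \cite{ST}, and the same is true of conjugacy of ergodic transformations \cite{FRW,FW}. Sabok conjectured that conjugacy of measure preserving transformations is complete \cite[\S4.1]{Open}. The weaker question whether $U(\ell_2)$ induces any complete relation appears in \cite{GP} and \cite[Question 9.3]{Sab}. Gao and Pestov \cite{GP} showed that actions of \emph{abelian} Polish groups reduce to actions of $U(\ell_2)$. Recently Ding, Li and Peng \cite{DLP} found a non-universal Polish group that induces a complete relation. Hevessy and Vejnar \cite{HV} found one with a faithful unitary representation; this does not decide the question, since inducing an action requires a closed subgroup.

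We show that all of these problems have the same complexity.

\begin{theorem}\label{T1}
Let $E$ be the isomorphism relation for separable C$^*$-algebras, one of the above relations for operator spaces and systems, or any other relation below a group action. Then $E$ is Borel reducible to each of the following:
\begin{enumerate}
\item The orbit equivalence relation of a Borel action of $U(\ell_2)$.
\item Conjugacy of mixing automorphisms of a standard probability space.
\item Isomorphism of factors with separable predual of any one of the types $\mathrm{II}_1$, $\mathrm{II}_\infty$ and $\mathrm{III}_\lambda$, $0<\lambda\leq1$.
\item Isomorphism of injective factors of type $\mathrm{III}_0$ with separable predual.
\end{enumerate}
\end{theorem}

\noindent The relations in (2)--(4) are themselves below a group action (see \cite{ST} for factors). They are therefore complete, and by \cite{Sab} they are Borel bireducible with isomorphism of separable C$^*$-algebras. Part (1) strengthens the main theorem of \cite{EFPRTT} and answers the question about $U(\ell_2)$. Part (2) proves Sabok's conjecture. We obtain (1) from the next result, which answers a question usually attributed to Kechris. For abelian groups, the statement about $U(\ell_2)$ is the theorem of \cite{GP}.

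\begin{theorem}\label{T2}
Every Polish group is a topological quotient of a closed subgroup of $\ell_2\rtimes S_\infty$, and hence of a closed subgroup of $U(\ell_2)$.
\end{theorem}

Both theorems rest on a construction in \S\ref{s.diag}, which presents a bounded Polish metric space, in an essentially unique way, as a quotient of a subset of a weighted Hamming cube. Parts (2)--(4) also use published results on Gaussian systems and on factors, which we state where they are needed.

\section{Diagrams}\label{s.diag}

Our main tools are the notion of a \emph{generic diagram} and Theorem \ref{t.lift}. The methods behind them are Fra\"iss\'e's construction, the gluing of median graphs along convex subgraphs, and approximate intertwining in the style of Elliott. No familiarity with these is assumed.

Let $\bbN=\{0,1,\ldots\}$. A \emph{weighted set} is a countable set $W$ with a function $w\colon W\to\{2^{-n}:n\in\bbN\}$. For $x,y\subseteq W$ put $w(x)=\sum_{h\in x}w(h)$, and write $x+y$ for the symmetric difference. Then
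\[
I(W)=\{x\subseteq W:w(x)<\infty\}
\]
is an abelian Polish group with the complete metric $w(x+y)$. An \emph{affine bijection} $I(W)\to I(W')$ is a map $x\mapsto\sigma(x)+c$, where $\sigma\colon W\to W'$ is a weight preserving bijection and $c\in I(W')$.

\begin{definition}
A \emph{diagram} $A$ consists of a weighted set $W_A$ of \emph{coordinates}, a nonempty family $X_A$ of finite subsets of $W_A$, and a set $L_A$ of \emph{labels}. A label is a pair $(s,r)$, where $s\subseteq W_A$ is finite and nonempty and $r>0$ is rational. The diagram is \emph{finite} if $W_A$ and $L_A$ are finite.

An \emph{embedding} $f\colon A\to B$ consists of a weight preserving injection $\iota\colon W_A\to W_B$ and a finite set $c\subseteq W_B$ such that $f(x)=\iota(x)+c$ maps $X_A$ into $X_B$, and
\begin{enumerate}
\item[(E1)] $(s,r)\in L_A$ if and only if $(\iota(s),r)\in L_B$;
\item[(E2)] every $z\in X_B$ agrees on $\iota(W_A)$ with $f(x)$ for some $x\in X_A$.
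\end{enumerate}
\end{definition}

A composition of embeddings is an embedding. From now on $Y$ and $Y'$ denote nonempty countable metric spaces of diameter at most $1/2$, with completions $\overline Y$ and $\overline{Y'}$.

\begin{definition}
A map $p\colon X_A\to Y$ is \emph{admissible} if for all distinct $x,y\in X_A$,
\begin{enumerate}
\item[(A1)] $d(px,py)<w(x+y)$;
\item[(A2)] $d(px,py)<r$ whenever $(x+y,r)\in L_A$.
\end{enumerate}
A \emph{$Y$-diagram} is a diagram with an admissible map, and a \emph{$Y$-embedding} is an embedding that commutes with these maps. We write $A\leq B$ if the inclusion $W_A\subseteq W_B$, with $c=\EMPTY$, is a $Y$-embedding. In that case (E2) says that $z\cap W_A\in X_A$ for all $z\in X_B$.

A $Y$-diagram $A$ is \emph{generic} if it is the union of a chain $A_0\leq A_1\leq\cdots$ of finite $Y$-diagrams with $\EMPTY\in X_{A_0}$, and has the following extension property. Whenever $B$ and $C$ are finite $Y$-diagrams and $f\colon B\to A$ and $j\colon B\to C$ are $Y$-embeddings, there is a $Y$-embedding $e\colon C\to A$ with $ej=f$.
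\end{definition}

Let $\overline X_A$ be the closure of $X_A$ in $I(W_A)$. An admissible map extends to a $1$-Lipschitz map $p\colon\overline X_A\to\overline Y$. A \emph{linked isometry} from $A$ to $A'$ is an isometric bijection $\varphi\colon\overline X_A\to\overline X_{A'}$ such that
\[
(x+y,r)\in L_A\iff(\varphi x+\varphi y,r)\in L_{A'}\qquad(x,y\in\overline X_A).
\]

\begin{theorem}\label{t.lift}
Let $(A,p)$ be a generic $Y$-diagram and $(A',p')$ a generic $Y'$-diagram.
\begin{enumerate}
\item For every linked isometry $\varphi$ from $A$ to $A'$ there is a unique isometric bijection $\gamma\colon\overline Y\to\overline{Y'}$ with $p'\varphi=\gamma p$.
\item Every isometric bijection $\gamma\colon\overline Y\to\overline{Y'}$ arises in this way. Moreover, $\varphi$ can be taken to be the restriction of an affine bijection $x\mapsto\sigma(x)+c$ such that $\sigma$ carries $L_A$ onto $L_{A'}$.
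\end{enumerate}
\end{theorem}

Before proving this we construct generic diagrams and record their basic properties. Let $\cM$ be the standard Borel space of metrics on $\bbN$ bounded by $1/2$.

\begin{lemma}\label{l.exist}
Generic $Y$-diagrams exist. For $Y=(\bbN,d)$ one can take $W_A\subseteq\bbN$, with each $A_m$ depending on $d\in\cM$ in a Borel way.
\end{lemma}

\begin{proof}
Let $f\colon B\to D$ and $j\colon B\to C$ be $Y$-embeddings of finite $Y$-diagrams. We first find a finite $D^+\geq D$ and a $Y$-embedding $e\colon C\to D^+$ with $ej=f$. After translating $X_D$ and $X_C$ and renaming coordinates, which we undo at the end, we may assume that $B\leq D$, $B\leq C$ and $W_D\cap W_C=W_B$. Then $X_D\cap X_C=X_B$. Define $D^+$ by taking the unions of the coordinates, points, labels and admissible maps of $D$ and $C$.

Both inclusions satisfy (E1), because a label of $C$ or $D$ supported in $W_B$ is a label of $B$. They satisfy (E2) because $z\cap W_D=z\cap W_B\in X_B$ for $z\in X_C$, and symmetrically. Admissibility need only be checked for $x\in X_D\setminus X_B$ and $y\in X_C\setminus X_B$. Put $x_0=x\cap W_B$ and $y_0=y\cap W_B$. Then $x\neq x_0$, $y\neq y_0$, and
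\[
w(x+y)=w(x+x_0)+w(x_0+y_0)+w(y_0+y),
\]
so (A1) follows from the triangle inequality. The set $x+y$ lies in neither $W_D$ nor $W_C$. It therefore has no label, and (A2) holds.

Let $A_0$ have one point and no coordinates. List, with infinite repetitions, all finite data that could describe a quadruple $(B,C,j,f)$ with coordinates in $\bbN$. If the $m$th entry consists of $Y$-diagrams and $Y$-embeddings $j\colon B\to C$ and $f\colon B\to A_m$, let $A_{m+1}=A_m^+$, with the least unused integers as new coordinates. Otherwise let $A_{m+1}=A_m$. An embedding of a finite diagram into the union is an embedding into $A_m$ for all large $m$, so the union is generic. For $Y=(\bbN,d)$ the list does not depend on $d$, and each step is decided by finitely many inequalities $d(i,i')<q$ with $q$ rational. Hence $d\mapsto A_m$ is Borel.
\end{proof}

\begin{lemma}\label{l.basic}
Let $(A,p)$ be a generic $Y$-diagram.
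\begin{enumerate}
\item $p(X_A)=Y$.
\item If $x,y\in X_A$, $r>d(px,py)$ is rational and $\e=2^{-n}$, then there are $x',y'\in X_A$ with $w(x+x')=w(y+y')=\e$ and $(x'+y',r)\in L_A$.
\item A set $z\in I(W_A)$ lies in $\overline X_A$ if and only if $z\cap W_{A_m}\in X_{A_m}$ for all $m$.
\item If $z,z'\in\overline X_A$ and $(z+z',r)\in L_A$, then $d(pz,pz')\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend $A_0$ by a coordinate $h$ of weight $1$ and the point $\{h\}$. Any value of $p(\{h\})$ is admissible, and the extension property applies.

(2) Choose $m$ with $x,y\in X_{A_m}$. Add coordinates $h,h'$ of weight $\e$, the points $x'=x+\{h\}$ and $y'=y+\{h'\}$ with $px'=px$ and $py'=py$, and the label $(x'+y',r)$. The only pair with difference $x'+y'$ is $\{x',y'\}$, and no old label applies to a pair containing a new point. So this is a $Y$-diagram extending $A_m$, and the extension property applies again.

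(3) The map $z\mapsto z\cap W_{A_m}$ is locally constant on $I(W_A)$, and $z\cap W_{A_m}\to z$ as $m\to\infty$.

(4) For large $m$ the points $z\cap W_{A_m}$ and $z'\cap W_{A_m}$ of $X_A$ have difference $z+z'$. Apply (A2) and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.lift}]
(1) Take $x,y,r,\e,x',y'$ as in Lemma \ref{l.basic}(2). Lemma \ref{l.basic}(4) gives $d(p'\varphi x',p'\varphi y')\leq r$, so $d(p'\varphi x,p'\varphi y)\leq r+2\e$. Thus $d(p'\varphi x,p'\varphi y)\leq d(px,py)$ on $X_A$, and by continuity on $\overline X_A$. The same argument for $\varphi^{-1}$ gives equality. Hence $px\mapsto p'\varphi x$ is a well-defined isometry. Its domain and range are dense by Lemma \ref{l.basic}(1), so it extends uniquely to $\gamma$.

(2) Use $\gamma$ to regard $Y$ and $Y'$ as dense subsets of one complete space. We construct finite diagrams $B_k$ and embeddings $j_k\colon B_k\to B_{k+1}$, $f_k\colon B_k\to A$ and $f_k'\colon B_k\to A'$ such that:
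\begin{enumerate}
\item[(a)] $d(pf_kx,p'f_k'x)<2^{-k}$ for all $x\in X_{B_k}$.
\item[(b)] For even $k$, $f_{k+1}$ is the inclusion of some $A_m$ with $m\geq k$, and $f_{k+1}j_k=f_k$. The embedding $f'_{k+1}j_k$ has the same coordinate map as $f_k'$, and differs from it by translation by one coordinate of weight $2^{-k}$.
\item[(c)] For odd $k$, (b) holds with the roles of $A$ and $A'$ exchanged.
\end{enumerate}
Let $B_0$ have one point and no coordinates, and let $f_0,f_0'$ send this point to $\EMPTY$. By symmetry it is enough to describe the step for even $k$.

Choose $m\geq k$ such that $f_k$ embeds $B_k$ into $A_m$. Let $B_{k+1}=A_m$ and $j_k=f_k$, and let $f_{k+1}$ be the inclusion. Since only finitely many strict inequalities are involved, we can perturb $p$ to an admissible map $q\colon X_{A_m}\to Y'$ with
\[
d(qz,pz)<2^{-k-1}\quad(z\in X_{A_m}),\qquad d(qf_kx,p'f_k'x)<2^{-k}\quad(x\in X_{B_k}).
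\]
Form a diagram $D$ from $B_k$ by adding a coordinate $h$ of weight $2^{-k}$ and all points $x+\{h\}$, $x\in X_{B_k}$, but no labels. Map $X_D$ to $Y'$ by
\[
x\mapsto p'f_k'x,\qquad x+\{h\}\mapsto qf_kx.
\]
This is admissible on each of the two copies of $X_{B_k}$. The difference of two points in different copies has no label, and
\[
d(p'f_k'x,qf_ky)\leq d(p'f_k'x,p'f_k'y)+d(p'f_k'y,qf_ky)<w(x+y)+2^{-k}.
\]
So $D$ is a $Y'$-diagram, and $f_k'$ extends to a $Y'$-embedding $e\colon D\to A'$. Now $x\mapsto e(x+\{h\})$ is a $Y'$-embedding of $(B_k,qf_k)$ into $A'$. Extend it along $j_k$ to a $Y'$-embedding $f_{k+1}'\colon(A_m,q)\to A'$. Then (b) holds for $k$ and (a) holds for $k+1$.

Let $\iota_k,\iota_k'$ be the coordinate maps of $f_k,f_k'$. The partial maps $\iota_k'\iota_k^{-1}$ increase to a weight preserving bijection $\sigma\colon W_A\to W_{A'}$, which carries $L_A$ onto $L_{A'}$ by (E1). There are finite sets $c_k$ with $f_k'x=\sigma(f_kx)+c_k$ for all $x\in X_{B_k}$. By (b) and (c), $w(c_k+c_{k+1})=2^{-k}$, so $c_k$ converges to some $c\in I(W_{A'})$. Put $\varphi(x)=\sigma(x)+c$.

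Let $x\in X_A$. For all large odd $k$ we have $x\in X_{B_k}$ and $f_kx=x$. Hence $\sigma(x)+c_k\in X_{A'}$ and $d(px,p'(\sigma(x)+c_k))<2^{-k}$. In the limit, $\varphi x\in\overline X_{A'}$ and $p'\varphi x=px$. Even $k$ give $\varphi^{-1}(X_{A'})\subseteq\overline X_A$ in the same way. By continuity $\varphi(\overline X_A)=\overline X_{A'}$ and $p'\varphi=p$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\subsection{The unitary group}
A Polish group $G$ is a closed subgroup of $\Iso(Z)$, where $Z$ is its completion in a compatible left invariant metric bounded by $1/2$. Let $Y\subseteq Z$ be countable and dense, let $A$ be a generic $Y$-diagram, and put $W=W_A$. The affine bijections of $I(W)$ form a Polish group $H$, the semidirect product of $I(W)$ with a closed subgroup of $\Sym(W)$. Those $\varphi(x)=\sigma(x)+c$ for which $\varphi(\overline X_A)=\overline X_A$ and $\sigma$ carries $L_A$ onto itself form a closed subgroup $H_A$.

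Theorem \ref{t.lift} gives a surjective homomorphism $\pi\colon H_A\to\Iso(Z)$. It is continuous, since $\pi(\varphi)(px)=p\varphi x$ and $p$ has dense range. By the open mapping theorem for Polish groups, $G$ is a quotient of the closed subgroup $\pi^{-1}(G)$ of $H$.

It remains to embed $H$. For $x\subseteq W$ define $a_x\in\bbR^{W\times\bbZ/2}$ by letting $a_x(h,i)$ be $\sqrt{w(h)}$ if $i=1_x(h)$, and $0$ otherwise. An element $\varphi(x)=\sigma(x)+c$ of $H$ acts on $W\times\bbZ/2$ by $\tilde\varphi(h,i)=(\sigma h,i+1_c(\sigma h))$, and $\tilde\varphi\cdot a_x=a_{\varphi x}$. Since $\|a_c-a_\EMPTY\|_2^2=2w(c)$, the map
\[
\varphi\mapsto(\tilde\varphi\cdot a_\EMPTY-a_\EMPTY,\ \tilde\varphi)
\]
is a homomorphism of $H$ into $\ell_2\rtimes S_\infty$, and $\varphi_n\to1$ exactly when the images tend to $1$. In turn, $\ell_2\rtimes S_\infty$ is a topological subgroup of $\Iso(\ell_2)$. As is well known, the latter embeds topologically into the unitary group of the separable Hilbert space generated by the positive definite kernel $e^{-\|u-v\|^2}$. Polish subgroups of Polish groups are closed, so Theorem \ref{T2} follows.

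An action of a quotient group lifts to an action with the same orbits. An action of a closed subgroup reduces to an action of the whole group by the Mackey--Hjorth theorem \cite[Theorem 3.5.2]{Gao}. This proves Theorem \ref{T1}(1).

\subsection{Configurations of vectors}
For the remaining parts we need a complete relation of a linear nature.

\begin{definition}
A \emph{configuration} $(\eta,\xi)$ consists of a linearly independent sequence $(\eta_j)_{j\in\bbN}$ in real $\ell_2$, with dense span and with $\langle\eta_i,\eta_j\rangle\geq0$ for all $i,j$, together with a sequence $(\xi_n)_{n\in\bbN}$ of unit vectors taken from $\{\eta_j:j\in\bbN\}$. We write $(\eta,\xi)\approx(\eta',\xi')$ if some orthogonal operator $O$ satisfies
\[
O\{\eta_j:j\in\bbN\}=\{\eta_j':j\in\bbN\}\quad\text{and}\quad\sum_n\|O\xi_n-\xi_n'\|^2<\infty.
\]
\end{definition}

\begin{theorem}\label{t.conf}
Every relation below a group action is Borel reducible to $\approx$.
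\end{theorem}

\begin{proof}
Isometry of Polish metric spaces is complete, by the theorem of Gao and Kechris \cite{GK}, obtained independently by Clemens. Replacing $d$ by $d/(2+2d)$, we see that the relation of having isometric completions is complete on $\cM$. Given $d\in\cM$, let $A$ be the generic diagram of Lemma \ref{l.exist}.

Let $W_n$ be the set of coordinates of weight $2^{-n}$, and write $x|n=x\cap(W_0\cup\dots\cup W_n)$. Put $P_n=\{x|n:x\in X_A\}$, let $P$ be the disjoint union of the $P_n$, and let $o_n$ be the element $\EMPTY$ of $P_n$. On $P_n$ we have the pseudometric $d_n(u,v)=w((u+v)\cap W_n)$. The map $z\mapsto z|n$ is locally constant, and each $W_{A_m}$ lies in some $W_0\cup\dots\cup W_n$. By Lemma \ref{l.basic}(3), therefore, $z\mapsto(z|n)_n$ identifies $\overline X_A$ with
\begin{equation}\label{e.branch}
\Big\{(u_n)\in\prod_nP_n:\ u_{n+1}|n=u_n\text{ for all }n,\ \sum_nd_n(u_n,o_n)<\infty\Big\},
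\end{equation}
and the metric becomes $\sum_nd_n$.

We colour certain finite subsets of $P$, allowing a set to have several colours. Each singleton in $P_n$ receives the colour ``level $n$''. Each pair consisting of $v\in P_{n+1}$ and $v|n\in P_n$ receives the colour ``edge''. Each pair $\{u,v\}\subseteq P_n$ with $(u+v,r)\in L_A$ receives the colour ``label $r$''. We claim that $d$ and $d'$ have isometric completions if and only if
\begin{equation}\label{e.tau}
\begin{gathered}
\text{some bijection $\tau\colon P\to P'$ preserves the colouring and the $d_n$,}\\
\text{and satisfies }\textstyle\sum_nd_n'(\tau o_n,o_n')<\infty.
\end{gathered}
\end{equation}
If the completions are isometric, take $\sigma$ and $c$ from Theorem \ref{t.lift}(2), and put $\tau u=\sigma(u)+c|n$ for $u\in P_n$. This satisfies \eqref{e.tau}, and the sum is $w(c)$.

Conversely, by \eqref{e.branch} a map $\tau$ as in \eqref{e.tau} induces an isometric bijection $\varphi\colon\overline X_A\to\overline X_{A'}$. We have $(z+z',r)\in L_A$ exactly when, for all large $n$, $d_n(z|n,z'|n)=0$ and $\{z|n,z'|n\}$ has the colour ``label $r$''. So $\varphi$ is a linked isometry, and Theorem \ref{t.lift}(1) proves the claim.

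We now express \eqref{e.tau} by inner products. Since $d_n$ is the square of a Hilbert space distance, the kernel $e^{-d_n}$ is positive semidefinite. Hence
\[
k_n(u,v)=e^{-2^{-n}}e^{-d_n(u,v)}+(1-e^{-2^{-n}})\delta_{uv}
\]
is strictly positive definite on $P_n$. So there are linearly independent unit vectors $\zeta_u$, $u\in P$, with $\langle\zeta_u,\zeta_v\rangle=k_n(u,v)$ on $P_n$, such that different levels are orthogonal. Their inner products determine the $d_n$, and for $u_n\in P_n$,
\begin{equation}\label{e.sum}
\sum_n\|\zeta_{u_n}-\zeta_{o_n}\|^2<\infty\iff\sum_nd_n(u_n,o_n)<\infty.
\end{equation}
Number the colours $2,3,\ldots$ once and for all. For each set $s$ of colour $m$ take a new unit vector $e_{s,m}$, orthogonal to the $\zeta_u$ and to the other new vectors. Let $\zeta_{s,m}$ be the positive multiple of $e_{s,m}+\sum_{u\in s}\zeta_u$ of norm $m$.

Let $(\eta_j)$ enumerate all the $\zeta_u$ and $\zeta_{s,m}$, and put $\xi_n=\zeta_{o_n}$. Identify the closed span with $\ell_2$ by the Gram--Schmidt process. The result is a configuration. All indices come from a fixed countable set, so we can enumerate them in a fixed order, and then the configuration is a Borel function of $d$.

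A map $\tau$ as in \eqref{e.tau} induces a bijection between the two families of vectors that preserves inner products. By \eqref{e.sum} the configurations are then equivalent. Conversely, let $O$ witness their equivalence. As the $\zeta_u$ are the only unit vectors in the family, $O\zeta_u=\zeta'_{\tau u}$ for a bijection $\tau$. The norm of $\zeta_{s,m}$ determines $m$, and its projection onto the closed span of the $\zeta_u$ determines $s$, by linear independence. So $\tau$ preserves the colouring. It also preserves the $k_n$, and \eqref{e.tau} follows from \eqref{e.sum}.
\end{proof}

\subsection{Mixing transformations}\label{s.mix}
Call $K\subseteq\bbT$ \emph{independent} if $z_1^{n_1}\cdots z_k^{n_k}=1$, for distinct $z_i\in K$ and integers $n_i$, forces all $n_i=0$. We use three published facts.
\begin{enumerate}
\item[(F1)] Some compact $\bbQ$-linearly independent subset of $\bbR$ carries a probability measure whose Fourier transform vanishes at infinity \cite{Rud}.
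\item[(F2)] If a continuous symmetric measure is concentrated on $K\cup K^{-1}$, with $K$ Borel and independent, then the stationary real Gaussian process with this spectral measure defines an automorphism with simple spectrum (\cite[Chapter 14, \S4]{CFS}; see also \cite{New}). In every ergodic self-joining of a Gaussian automorphism with simple spectrum, the two copies of the process are jointly Gaussian \cite{LPT}.
\item[(F3)] A weakly mixing compact group extension of a mixing automorphism is mixing \cite{Rdl}.
\end{enumerate}

The measure in (F1) is continuous. After removing at most one point from its carrier, we may assume that $2\pi$ is not in the rational span of the carrier. Choose a remaining point $x_0$ of the support, and push the measure forward by $x\mapsto e^{i(x-x_0)}$. We obtain a continuous probability measure $\nu$ on $\bbT$ with $\hat\nu(n)\to0$ and with $1$ in its support. It is concentrated on an independent Borel set $K$, the image of the carrier without $x_0$. Note that $K\cap K^{-1}=\EMPTY$. Fix disjoint Borel sets $K_n\subseteq K$ of positive measure with $|1-z|\leq2^{-n}$ on $K_n$.

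Let $\cH=L^2(\bbT,\nu;\ell_2\otimes\bbC)$, and let $U$ be multiplication by $z$. Regard vectors of $\ell_2$ as constant functions in $\cH$. Let $(\Omega,\mu)$ be the Gaussian probability space of $\cH$, considered as a \emph{real} Hilbert space. Thus there is a real-linear isometry $g\colon\cH\to L^2(\Omega;\bbR)$ whose values are centred Gaussian variables generating the $\sigma$-algebra. Each orthogonal operator $V$ of $\cH$ induces an automorphism $S_V$ of $\Omega$ with $g(v)\circ S_V=g(Vv)$. Since $U^n\to0$ weakly, $S=S_U$ is mixing.

\begin{lemma}\label{l.gauss}
\begin{enumerate}
\item A real-linear orthogonal operator $V$ of $\cH$ that commutes with $U$ has the form $(Vv)(z)=V(z)v(z)$ for a measurable field of unitaries $V(z)$.
\item In an ergodic self-joining of $S$, the variable $g(v)\otimes1+1\otimes g(v')$ is Gaussian for all $v,v'\in\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
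As $K\cap K^{-1}=\EMPTY$, every bounded Borel function on $K$ extends to one on $\bbT$ that satisfies $\phi(\bar z)=\overline{\phi(z)}$. Trigonometric polynomials with real coefficients are therefore weak$^*$ dense in $L^\infty(\nu)$. So $V$ commutes with $L^\infty(\nu)$, including the constant $i$, and (1) follows.

For (2), write $v(z)=\|v(z)\|v_0(z)$ with $\|v_0(z)\|=1$, and define $v_0'$ likewise. By the same density, $v$ lies in the closed real span of the $U^nv_0$, and similarly for $v'$. The processes $g(U^nv_0)$ and $g(U^nv_0')$ both have the symmetrization of $\nu$ as spectral measure. The given joining restricts to an ergodic joining of these processes, and (F2) applies.
\end{proof}

Put $Q(v)=g(v)^2+g(iv)^2-2\|v\|^2$. Given a configuration $(\eta,\xi)$, define
\[
a(z)=\sum_n\nu(K_n)^{-1/2}1_{K_n}(z)\,\xi_n,\qquad b(z)=(1-z)a(z).
\]
Then $b\in\cH$, whereas $a\notin\cH$. Let $J=\{*\}\cup\bbN$. On the fixed probability space $\Omega\times\bbT^J$ define $T=T_{\eta,\xi}$ by
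\[
T\big(\omega,t_*,(t_j)_j\big)=\big(S\omega,\ e^{ig(b)(\omega)}t_*,\ (e^{iQ(\eta_j)(\omega)}t_j)_j\big).
\]
This depends continuously on $b$ and $\eta$, so it is a Borel function of the configuration. By Theorem \ref{t.conf}, the next result proves Theorem \ref{T1}(2).

\begin{theorem}\label{t.mix}
Each $T_{\eta,\xi}$ is mixing and conjugate to its inverse. Moreover, $T_{\eta,\xi}$ and $T_{\eta',\xi'}$ are conjugate if and only if $(\eta,\xi)\approx(\eta',\xi')$.
\end{theorem}

\begin{proof}
For a character $\chi(t)=t_*^m\prod_jt_j^{n_j}$ of $\bbT^J$ put $F_\chi=m\,g(b)+\sum_jn_jQ(\eta_j)$. Expanding $f\in L^2(\Omega\times\bbT^J)$ as $\sum_\chi f_\chi(\omega)\chi(t)$, we have
\begin{equation}\label{e.four}
(f\circ T)_\chi=e^{iF_\chi}\,(f_\chi\circ S).
\end{equation}
Suppose $f\neq0$ and $f\circ T=e^{iF}f$, where $F$ is a real function on $\Omega$. Choose $\chi$ with $f_\chi\neq0$. By \eqref{e.four} and ergodicity of $S$, $|f_\chi|$ is constant, and
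\begin{equation}\label{e.cob}
e^{i(F-F_\chi)}=(f_\chi\circ S)/f_\chi.
\end{equation}
Equations of this kind are the subject of Theorem \ref{t.coc} in the appendix.

\emph{Mixing.} Let $f$ be an eigenfunction, so that $F$ is constant. Whenever $f_\chi\neq0$, Theorem \ref{t.coc} gives $ma\in\cH$ and $\sum_jn_j\,\eta_j\otimes\eta_j=0$. Hence $m=0$, and all $n_j=0$ by linear independence. So $f$ is an eigenfunction of $S$, and is constant. Thus $T$ is weakly mixing, and it is mixing by (F3).

\emph{The inverse.} Let $\kappa$ be pointwise complex conjugation on $\cH$. Then $\kappa U=U^{-1}\kappa$, $\kappa\eta_j=\eta_j$, $U\kappa b=-b$ and $Q(v)\circ S_\kappa=Q(\kappa v)$. Substitution shows that
\[
\Theta\big(\omega,t_*,(t_j)_j\big)=\big(S_\kappa\omega,\ t_*,\ (e^{-iQ(\eta_j)(\omega)}\,\overline{t_j})_j\big)
\]
satisfies $\Theta T=T^{-1}\Theta$.

\emph{Equivalence implies conjugacy.} Write $T'=T_{\eta',\xi'}$. Suppose $O$ witnesses $(\eta,\xi)\approx(\eta',\xi')$, with $O\eta_j=\eta'_{\sigma j}$. Let $V$ be $O$ acting pointwise on $\cH$, and put $v(z)=Oa(z)-a'(z)$. Then $\|v\|^2=\sum_n\|O\xi_n-\xi_n'\|^2<\infty$ and $Vb-b'=v-Uv$. Therefore
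\[
\Psi\big(\omega,t_*,(t_j)_j\big)=\big(S_V\omega,\ e^{-ig(v)(\omega)}t_*,\ (t_{\sigma j})_j\big)
\]
satisfies $\Psi T'=T\Psi$.

\emph{Conjugacy implies equivalence.} Let $\Psi$ be any isomorphism with $\Psi T'=T\Psi$, and write $\Phi f=f\circ\Psi$. We first show that $\Phi g(\cH)=g(\cH)$.

Since $T'$ is ergodic, the first coordinates of $\Psi(\omega,t)$ and $(\omega,t)$ define an ergodic self-joining of $S$. By Lemma \ref{l.gauss}(2), the closure $\mathcal E$ of $\Phi g(\cH)+g(\cH)$ consists of centred Gaussian variables. The $T'$-invariant subspace $\mathcal E_0=\mathcal E\ominus g(\cH)$ is thus independent of $g(\cH)$, that is, of $\omega$. Consequently, if $e_1,\ldots,e_k\in\mathcal E_0$ are orthonormal, then the functions $e_l(\omega,\cdot)$ are orthonormal in $L^2(\bbT^J)$ for almost every $\omega$. Bessel's inequality gives $\sum_l|(e_l)_\chi(\omega)|^2\leq1$ for each $\chi$. Hence $f\mapsto f_\chi$ is a Hilbert--Schmidt operator on $\mathcal E_0$. For $f\in\mathcal E_0$ we have $f\circ T'^{\,n}\to0$ weakly, so by \eqref{e.four} and compactness,
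\[
\|f_\chi\|=\|(f\circ T'^{\,n})_\chi\|\to0.
\]
Thus $\mathcal E_0=0$ and $\Phi g(\cH)\subseteq g(\cH)$. Symmetry gives equality.

It follows that $\Phi g(v)=g(Vv)$ for an orthogonal operator $V$ commuting with $U$. By Lemma \ref{l.gauss}(1), $V$ is given by a field of unitaries $V(z)$. In particular $\Phi Q(v)=Q(Vv)$.

The function $f=\Phi t_j$ satisfies $f\circ T'=e^{iQ(V\eta_j)}f$. By \eqref{e.cob} for $T'$ and Theorem \ref{t.coc}(2), there are integers $n_l$, almost all zero, such that
\[
V(z)\eta_j\otimes\overline{V(z)\eta_j}=\sum_ln_l\,\eta_l'\otimes\eta_l'\quad\text{for almost every }z.
\]
By linear independence, the rank of the right side is the number of nonzero $n_l$. So there is exactly one such $l$, say $l=\sigma j$. Moreover $n_l>0$ and $V(z)\eta_j\in\sqrt{n_l}\,\bbT\eta_l'$ almost everywhere. The same argument for $\Psi^{-1}$ gives $V(z)^{-1}\eta'_l\in\sqrt{n'}\,\bbT\eta_{j'}$ for some $j'$ and some positive integer $n'$. This forces $j'=j$ and $n_l=1$. By symmetry $\sigma$ is a permutation of $\bbN$, and
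\[
V(z)\eta_j\in\bbT\eta'_{\sigma j}\quad\text{for all $j$ and almost every $z$.}
\]
Since all inner products in a configuration are nonnegative, $\langle\eta_i,\eta_j\rangle=\langle\eta'_{\sigma i},\eta'_{\sigma j}\rangle$. Thus $O\eta_j=\eta'_{\sigma j}$ defines an orthogonal operator.

Finally, $f=\Phi t_*$ satisfies $f\circ T'=e^{ig(Vb)}f$. By \eqref{e.cob} and Theorem \ref{t.coc}(1), there is an integer $m$ such that $V(z)a(z)-ma'(z)$ is square integrable. In other words,
\[
\sum_n\frac1{\nu(K_n)}\int_{K_n}\|V(z)\xi_n-m\xi_n'\|^2\,d\nu(z)<\infty.
\]
Each term is at least $(1-|m|)^2$, so $|m|=1$. Since $V(z)\xi_n\in\bbT O\xi_n$, the $n$th term is then at least $2-2\langle O\xi_n,\xi_n'\rangle=\|O\xi_n-\xi_n'\|^2$. Hence $(\eta,\xi)\approx(\eta',\xi')$.
\end{proof}

\subsection{Factors}
Fix a nonatomic standard probability space $X$. For each type we attach a factor to every mixing automorphism $T$ of $X$. Conjugate automorphisms will visibly give isomorphic factors. Each factor is generated by a sequence of operators on a fixed Hilbert space that depend strongly continuously on $T$, so the assignment is Borel for the Effros Borel structure. The automorphisms of Theorem \ref{t.mix} are conjugate to their inverses. It is therefore enough to show that \emph{the factor determines $T$ up to conjugacy and inversion}.

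Let $\Gamma=\bbF_2\times\bbF_2$. We use the following facts about free ergodic probability measure preserving actions of $\Gamma$. The idea of combining (R1) with the work of Monod and Shalom is taken from \cite{PV}.
\begin{enumerate}
\item[(R1)] The crossed product has a unique Cartan subalgebra up to unitary conjugacy \cite[Theorem 1.1]{PV}.
\item[(R2)] The $t$-amplification of the orbit equivalence relation has second $\ell^2$-Betti number $\beta_2^{(2)}(\Gamma)/t=1/t$ \cite{Gab}.
\item[(R3)] If two such actions are orbit equivalent, and both copies of $\bbF_2$ act ergodically in each, then the actions are conjugate up to an automorphism of $\Gamma$ \cite[Theorem 1.6]{MS}.
\end{enumerate}

Fix an epimorphism $\theta\colon\bbF_2\to\bbZ$. Let $\gamma=(\gamma_1,\gamma_2)\in\Gamma$ act on the set $\bbF_2$ by $\gamma\cdot k=\gamma_1k\gamma_2^{-1}$, and on $X^{\bbF_2}$ by
\[
(\gamma\cdot x)_{\gamma\cdot k}=T^{\theta(\gamma_1)}x_k.
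\]
Every $\gamma\neq1$ moves an index, so this action is essentially free. Decompose $L^2(X^{\bbF_2})=\bigoplus_sL_s$ over the finite sets $s\subseteq\bbF_2$, where $L_s$ is the tensor product of the mean zero functions of the coordinates in $s$. Then $\gamma L_s=L_{\gamma\cdot s}$. Each copy of $\bbF_2$ permutes the nonempty finite sets freely, so it acts on $L^2\ominus\bbC$ by a multiple of its regular representation. In particular it acts strongly ergodically. Let
\[
M_T=L^\infty(X^{\bbF_2})\rtimes\Gamma.
\]
This is a II$_1$ factor. Since $\Gamma$ is not inner amenable and the action is strongly ergodic, $M_T$ does not have property Gamma \cite{Cho}.

\begin{lemma}\label{l.factor}
If $M_{T'}$ is isomorphic to an amplification $M_T^t$, then $T'$ is conjugate to $T$ or $T^{-1}$.
\end{lemma}

\begin{proof}
By (R1) and \cite{FM}, the orbit equivalence relation for $T'$ is isomorphic to the $t$-amplification of that for $T$. By (R2), $t=1$. By (R3), there is a measure preserving automorphism $\Phi$ of $L^\infty(X^{\bbF_2})$ that conjugates the first action to the second, up to some $\delta\in\Aut(\Gamma)$. Let $\cA_k$ be the algebra of the $k$th coordinate.

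Let $\Lambda\leq\Gamma$ be a nonabelian free group. The joint stabilizer of two distinct indices is cyclic, so at most one index has a finite $\Lambda$-orbit. A $\Lambda$-invariant function has no component in $L_s$ when $s$ has an infinite orbit. Hence, for either action, the fixed algebra of $\Lambda$ is contained in a single $\cA_k$.

The group $\Lambda=\{(\gamma_1,\gamma_1):\theta(\gamma_1)=0\}$ acts trivially on $\cA_1$, so its fixed algebra is exactly $\cA_1$. Then $\Phi(\cA_1)$ is the fixed algebra of $\delta(\Lambda)$, and lies in some $\cA_k$. Composing $\Phi$ with an element of $\Gamma$, we may assume $k=1$. In the same way $\Phi^{-1}(\cA_1)$ lies in some $\cA_l$. Since it contains $\cA_1$, we get $l=1$ and $\Phi(\cA_1)=\cA_1$.

The stabilizer of $\cA_1$ in $\Gamma$ is the diagonal subgroup, which acts on $\cA_1$ through the powers of $T$, respectively $T'$. So $\Phi$ conjugates the infinite cyclic group generated by $T$ onto that generated by $T'$.
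\end{proof}

The lemma settles type II$_1$ with $M_T$, and type II$_\infty$ with $M_T\ovt B(\ell_2)$.

For $0<\lambda\leq1$ we follow the tensoring method of \cite{ST} and use $M_T\ovt R_\lambda$, where $R_\lambda$ is the injective factor of type III$_\lambda$. Its continuous core is $M_T\ovt R\ovt B(\ell_2)\ovt\mathcal Z$, where $R$ is the hyperfinite II$_1$ factor and $\mathcal Z$ is abelian. Suppose the factors for $T$ and $T'$ are isomorphic. By uniqueness of the central decomposition, $M_T\ovt R$ and $M_{T'}\ovt R$ are stably isomorphic, and hence isomorphic, since $R^t\cong R$. By Popa's theorem \cite[Theorem 5.1]{Pop}, two II$_1$ factors without property Gamma that become isomorphic after tensoring with $R$ are amplifications of one another. Lemma \ref{l.factor} now completes the proof of Theorem \ref{T1}(3).

For Theorem \ref{T1}(4), fix an automorphism $\alpha$ of $R\ovt B(\ell_2)$ that scales the trace by $e^{-1}$, and let
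\[
N_T=\big(L^\infty(X)\ovt R\ovt B(\ell_2)\big)\rtimes_{T\otimes\alpha}\bbZ.
\]
This is an injective factor, given by a discrete decomposition. By \cite{CT}, its flow of weights is the flow built over $T$ under the constant ceiling $1$, up to the convention for the direction of time. That flow is properly ergodic, so $N_T$ has type III$_0$. The flow of weights is an isomorphism invariant, and the ergodic components of its time one map are copies of $T^{\pm1}$. So $N_T$ determines $T$ up to conjugacy and inversion. \qed

\section{Concluding remarks}

(1) The first concluding remark of \cite{EFPRTT} leaves open whether, for isomorphism of von Neumann algebras, the upper bound by an action of $U(\ell_2)$ is sharper than the bound by an action of the Urysohn isometry group. Theorem \ref{T1} shows that the two bounds coincide and that both are attained.

(2) The automorphisms of \S\ref{s.mix} are compact extensions of one Gaussian system, whose spectral type is singular on the first chaos. Our argument depends on this structure, and says nothing about the following.

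\begin{question}
Is conjugacy of $K$-automorphisms complete?
\end{question}

\section*{Appendix}

Here we prove the result on cocycles used in Theorem \ref{t.mix}, keeping the notation of \S\ref{s.mix}. For cocycles without the quadratic part, compare \cite{LLS}. The rotation in the proof is the Gaussian form of Popa's malleable deformations.

\begin{appthm}\label{t.coc}
Let $F=g(u)+\sum_{j=1}^kn_jQ(v_j)$, where $u,v_j\in\cH$ and $n_j\in\bbR$. Suppose that $e^{iF}=\lambda\,(\psi\circ S)/\psi$ for some $\lambda\in\bbT$ and some measurable $\psi\colon\Omega\to\bbT$. Then
\begin{enumerate}
\item the function $u(z)/(1-z)$ belongs to $\cH$;
\item $\sum_jn_j\,v_j(z)\otimes\overline{v_j(z)}=0$ for $\nu$-almost every $z$.
\end{enumerate}
\end{appthm}

\begin{proof}
A real polynomial $\Pi$ of degree at most two in finitely many jointly Gaussian variables can be written, up to a constant, as $\sum_l(\alpha_lx_l^2+\beta_lx_l)$ with independent standard Gaussians $x_l$. Computing the characteristic function gives
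\begin{equation}\label{e.var}
|\mathbb Ee^{i\Pi}|^{-4}=\prod_l(1+4\alpha_l^2)\exp\frac{2\beta_l^2}{1+4\alpha_l^2}\geq\prod_l(1+4\alpha_l^2+2\beta_l^2)\geq1+2\Var\Pi.
\end{equation}

Let $\rho_\vartheta\colon\Omega\times\Omega\to\Omega$ be the measure preserving map determined by
\[
g(v)\circ\rho_\vartheta=\cos\vartheta\;g(v)\otimes1+\sin\vartheta\;1\otimes g(v).
\]
It intertwines $S\times S$ with $S$. For every $f\in L^2(\Omega)$ we have $f\circ\rho_\vartheta\to f\circ\rho_0$ in $L^2$ as $\vartheta\to0$, because this holds for polynomials. Fix $0<\vartheta<\pi/2$ such that $\phi=(\psi\circ\rho_\vartheta)/(\psi\circ\rho_0)$ satisfies $\|\phi-1\|_2\leq1/4$.

Write $\sum_{l=0}^{m-1}F\circ S^l=G_m+H_m$, where $G_m$ comes from $g(u)$ and $H_m$ from the $Q(v_j)$. Put $\Pi_m=(G_m+H_m)\circ\rho_\vartheta-(G_m+H_m)\circ\rho_0$. Then
\[
e^{i\Pi_m}=\big(\phi\circ(S\times S)^m\big)/\phi,
\]
so $|\mathbb Ee^{i\Pi_m}|\geq1/2$. By \eqref{e.var}, $\Var\Pi_m\leq8$. Since $G_m$ and $H_m$ lie in the first and second Wiener chaos respectively,
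\[
\Var\Pi_m=2(1-\cos\vartheta)\|G_m\|^2+2(1-\cos^2\vartheta)\|H_m\|^2.
\]
Thus $\|G_m\|$ and $\|H_m\|$ are bounded in $m$.

Let $D(z,y)=\sum_jn_j\,v_j(z)\otimes\overline{v_j(y)}$. From $Q(v)\circ S=Q(Uv)$ and $\mathbb E\,Q(v)Q(v')=4|\langle v,v'\rangle|^2$ we obtain
\[
\|G_m\|^2=\int\frac{|1-z^m|^2}{|1-z|^2}\|u(z)\|^2\,d\nu(z),\qquad
\|H_m\|^2=4\iint\frac{|1-(z\bar y)^m|^2}{|z-y|^2}\|D(z,y)\|^2\,d\nu(z)\,d\nu(y).
\]
For $t\in\bbT\setminus\{1\}$, the Ces\`aro means of $|1-t^m|^2$ tend to $2$. As $\nu$ is continuous, Fatou's lemma gives (1), and also
\begin{equation}\label{e.diag}
\iint\frac{\|D(z,y)\|^2}{|z-y|^2}\,d\nu(z)\,d\nu(y)<\infty.
\end{equation}

Suppose (2) fails. By Lusin's theorem there are $\e>0$ and a compact set $C$ with $\nu(C)>0$ on which all $v_j$ are continuous and $\|D(z,z)\|\geq2\e$. Divide $\bbT$ into $N$ equal arcs. For large $N$, we have $\|D(z,y)\|\geq\e$ whenever $z,y\in C$ lie in the same arc. By the Cauchy--Schwarz inequality, the set of such pairs has measure at least $\nu(C)^2/N$, and on it $|z-y|\leq2\pi/N$. So the integral in \eqref{e.diag} is at least $\e^2\nu(C)^2N/(4\pi^2)$ for all large $N$, a contradiction.
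\end{proof}

\end{document}
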